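\documentclass[12pt,notitlepage]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[The twelfth moment and the Weyl bound]{The twelfth moment and the Weyl bound for self-dual $\GL_2$ $L$-functions in the level aspect}
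\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the twelfth moment of the central $L$-values of the newforms of level $q^2$ and trivial character by $q^{4+\eps}$. This contains the Weyl bound for each form, and shows that very few forms come close to it. The result is unconditional for almost all $q$. For every $q$ it follows from the Riemann hypothesis for Dirichlet $L$-functions, of which a proof was recently announced. We also show unconditionally that the self-dual twists by a character of cube-free conductor $q$ of forms with an additional level $N$ have central values $\ll (q^{1/3}N^{5/18})^{1+\eps}$.
\end{abstract}

\maketitle

\section{Introduction}
Let $F$ be a newform of level $M$ and trivial central character. The convexity bound for its central value is $L(1/2,F)\ll M^{1/4+\eps}$. The estimate with exponent $1/6$ is named after Weyl, and in the level aspect it is known only for levels of special shape. The first examples are due to Conrey and Iwaniec \cite{CI}, who treated quadratic twists by means of a cubic moment. Petrow and Young \cite{PY2} proved, for every primitive non-quadratic character $\chi$ of cube-free conductor $q$, that
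\begin{equation}\label{eq:PY}
\sum_{m\mid q}\sum_{f}L(1/2,f\otimes\chi)^3+\int_{-T}^{T}|L(1/2+it,\chi)|^6\,dt\ll_{T,\eps}q^{1+\eps}.
\end{equation}
Here $f$ runs over the newforms of level $m$, central character $\overline\chi^2$, and weight or spectral parameter at most $T$. The twists $f\otimes\chi$ have level $q^2$ and nonnegative central values, so \eqref{eq:PY} gives the Weyl bound for each of them. The same authors later allowed arbitrary $q$ \cite{PY3}, and with Hu \cite{HPY} they reached all forms of odd square level. Mujdei \cite{Mu} has found an asymptotic formula after a small additional average over $\chi$.

A proof of the generalized Riemann hypothesis for Dirichlet $L$-functions has very recently been announced \cite{Liu}. It would supersede \eqref{eq:PY} as far as the integral is concerned, but it makes no assertion about cusp forms. In this paper we strengthen the bounds that \eqref{eq:PY} gives for cusp forms, in two directions.

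First, there are about $q$ families of the kind \eqref{eq:PY} at level $q^2$, and the cubic moment allows the Weyl bound to be attained in every one of them. In archimedean aspects such behavior is excluded by the twelfth moment estimates of Heath-Brown \cite{HB} for $\zeta(s)$ and of Jutila \cite{Ju} for Maass forms of level one. Analogues for Dirichlet $L$-functions were found by Nunes \cite{Nu} for smooth moduli and by Mili\'cevi\'c and White \cite{MW} for prime powers. We obtain the level-aspect analogue of Jutila's theorem, by a method that makes no use of the factorization of $q$.

Second, if $f$ has an additional level $N$, then a Lindel\"of-on-average bound for the cubic moment yields $L(1/2,f\otimes\chi)\ll (Nq)^{1/3+\eps}$, as in \cite{PY1} for quadratic $\chi$. We lower the exponent of $N$ while keeping the Weyl exponent in $q$.

\subsection{Statement of results}
Fix $T\geq 1$. By a \emph{newform} we mean a cuspidal newform that is either holomorphic of weight at most $T$, or a Maass form with spectral parameter at most $T$ in absolute value. Let $\cH(M)$ be the set of newforms of level $M$ and trivial central character.

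We write GRH for the Riemann hypothesis for \emph{Dirichlet} $L$-functions. We have not verified the proof in \cite{Liu}, so we display GRH as a hypothesis wherever it is used. No hypothesis is made on $L$-functions of higher degree.

\begin{theorem}\label{thm:twelfth}
Assume GRH. Then for every $q\geq 1$ we have
\begin{equation}\label{eq:twelfth}
\sum_{F\in\cH(q^2)}L(1/2,F)^{12}\ll_{\eps}q^{4+\eps}.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:almostall}
Let $\eps,A>0$. Unconditionally, \eqref{eq:twelfth} holds for all $q\leq Q$ with at most $O_{\eps,A}(Q(\log Q)^{-A})$ exceptions. In particular, it holds for almost all primes.
\end{theorem}

Any single term of \eqref{eq:twelfth} gives the Weyl bound $L(1/2,F)\ll q^{1/3+\eps}$. For comparison, the cubic moments bound the left side of \eqref{eq:twelfth} by $q^{5+\eps}$, and the fourth moment together with the Weyl bound gives $q^{14/3+\eps}$. Even a sharp fifth moment would give only $q^{13/3+\eps}$.

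\begin{coro}\label{coro:few}
Whenever \eqref{eq:twelfth} holds, we have $L(1/2,F)\leq q^{1/3-\delta}$ for all but $O(q^{12\delta+\eps})$ forms $F\in\cH(q^2)$.
\end{coro}

Next we allow an additional level. The following result is unconditional.

\begin{theorem}\label{thm:level}
Let $\chi$ be primitive of cube-free conductor $q>1$, and let $(N,q)=1$. Let $f$ be a newform of level $Nm$, where $m\mid q$, with central character $\overline\chi^2$. Then
\[
L(1/2,f\otimes\chi)\ll_\eps q^{1/3+\eps}N^{5/18+\eps}.
\]
\end{theorem}

The twist $f\otimes\chi$ lies in $\cH(Nq^2)$. Thus Theorem \ref{thm:level} is subconvex for $N\leq q^{6-\delta}$, while the bound $(Nq)^{1/3+\eps}$ is subconvex for $N\leq q^{2-\delta}$. It is of most interest when $N$ is a small power of $q$; see Khan \cite{Kh} for the case in which $N$ and $q$ are comparable. Under GRH the local conditions can be removed.

\begin{theorem}\label{thm:general}
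Assume GRH, and let $M=Nq^2$ with $N$ square-free and $q>1$. Then $L(1/2,F)\ll_\eps M^\eps q^{1/3}N^{5/18}$ for every $F\in\cH(M)$. Moreover, after the removal of $O_\eps(M^\eps)$ forms,
\[
\sum_{F\in\cH(M)}L(1/2,F)^{12}\ll_\eps M^\eps N^3q^4 .
\]
\end{theorem}

Finally, for each individual $\chi$ we reach the Weyl exponent in both $q$ and $N$, for all forms of almost all square-free levels $N$ beyond a small power of $q$.

\begin{theorem}\label{thm:mostN}
Assume GRH. Let $\chi$ be as in Theorem \ref{thm:level}, $Z\geq1$ and $0<\delta\leq 1/6$. The number of newforms $f$ as in that theorem, with $N\in(Z,2Z]$ square-free and
\[
L(1/2,f\otimes\chi)>q^{1/3}N^{1/6+\delta},
\]
is $O_\eps((qZ)^\eps Z^{1-6\delta})$.
\end{theorem}

\subsection{Remarks}
We outline the argument. The forms in $\cH(Nq^2)$ are sorted into families according to a representation $\rho$ of a finite group. The cubic moment over one family, twisted by a Hecke eigenvalue $\lambda(\ell)$, has a main term of size $Nq\ell^{-1/2}$ and a dual term of size at most $q(N\ell)^{1/2}$. The dual term is a weighted fourth moment of Dirichlet $L$-functions modulo $q\ell$.

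The main point is that the weights for different $\rho$ come from matrix coefficients, and are therefore orthogonal. Given the eighth moment of Dirichlet $L$-functions, the $\ell^2$-norm of \emph{all} the dual terms then satisfies the same bound as a single one. This step requires no evaluation of character sums. If each of $J$ families contains a form with central value at least $V$, an amplifier of length $Y$ leads to
\[
V^3\ll M^\eps\big(NqY^{-1}+qN^{1/2}YJ^{-1/2}\big),
\]
and the best choice of $Y$ gives $J\ll M^\eps N^3q^4V^{-12}$. A few forms may have abnormally small eigenvalues at the primes near $Y$. For these we amplify at squares of primes, which produces the exponent $5/18$.

The duality between cubic and fourth moments is due to Motohashi \cite{Mo}. Our derivation from the pre-trace formula is close to that of Wu \cite{Wu}; see also Nelson \cite{Ne}. The amplifiers are those of Duke, Friedlander and Iwaniec \cite{DFI}, and the abnormal forms are counted by Linnik's method, as in Duke and Kowalski \cite{DK}. Theorem \ref{thm:level} rests on the character sum estimate of \cite{PY2}.

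One would most like to have $L(1/2,F)\ll q^{1/3-\delta}$ for \emph{every} $F\in\cH(q^2)$. We do not prove this. Our method would need a power saving in an individual dual term, and we do not know how to obtain one even under GRH. We also make no attempt at uniformity in $T$.

\subsection{Organization of the paper}
Section \ref{sec:forms} collects the automorphic background. Section \ref{sec:setup} reduces the twisted cubic moment to a sum over integer matrices, which is studied in Sections \ref{sec:Phi} and \ref{sec:S}. The amplifier is introduced in Section \ref{sec:amp}, and the theorems are deduced in Section \ref{sec:final}.

\subsection{Convention}
Implied constants may depend on $T$, on $\eps$, and on the small parameter $\eta$ of Sections \ref{sec:amp} and \ref{sec:final}. The value of $\eps$ may change from line to line. From now on $M=Nq^2$, where $q>1$ and $p^2\nmid N$ for every prime $p\mid q$. This covers all the levels above. We write $\tau$ for the divisor function.

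\section{Automorphic forms and $L$-functions}\label{sec:forms}
Let $G=\PGL_2$, and give $G(\Q)\backslash G(\A)$ its invariant probability measure. We identify a newform with the cuspidal representation $\pi=\pi_\infty\otimes\pi_{\rm fin}$ that it generates.

\subsection{Types}
Let $R$ be the ring of matrices
\[
\gamma=(a,b,c,d):=\begin{pmatrix}a&b\\Nc&d\end{pmatrix},\qquad a,b,c,d\in\Z,
\]
so that $\det\gamma=ad-Nbc$. Put $n^+(x)=(1,x,0,1)$, $n^-(x)=(1,0,x,1)$ and $t(y)=\diag(y,1)$. Let $K=(R\otimes\widehat\Z)^\times=K_0(N)$, and let $K'$ be the subgroup on which $b\equiv c\equiv0\pmod q$. Then $K'=t(q)K_0(M)t(q)^{-1}$. By newform theory \cite{Ca}, for $\pi\in\cH(M)$ the $K'$-fixed vectors of $\pi_{\rm fin}$ form a line. Let $v$ be a unit vector on it.

The kernel of the map from $K$ onto $\Gamma:=(R/qR)^\times$ lies in $K'$. Hence the $K$-translates of $v$ span a representation $\rho$ of $\Gamma$, which we call the \emph{type} of $\pi$. The vector $v$ generates $\rho$ and spans the vectors fixed by the diagonal subgroup $\Gamma'\subset\Gamma$, so $\rho$ is irreducible. It factors as $\otimes_{p\mid q}\rho_p$. Sums over $\rho$ will run over the isomorphism classes of types of members of $\cH(M)$. Define
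\[
\Phi_\rho(\gamma)=\langle v,\rho(\gamma)v\rangle\quad\text{if }(\det\gamma,q)=1,\qquad \Phi_\rho(\gamma)=0\quad\text{otherwise}.
\]
This is a function on $R/qR=(\Z/q\Z)^4$.

\begin{lemma}\label{lem:type}
We have $d_\rho:=\dim\rho\leq\varphi(q)\tau(M)$. If $p^j\,\|\,q$, then
\begin{equation}\label{eq:meanzero}
\sum_{x\bmod p^j}\rho_p(n^\pm(x))v_p=0.
\end{equation}
\end{lemma}

\begin{proof}
The center acts trivially, so $\Gamma'$ acts on $\rho$ through characters $\psi(a/d)$ with $\psi$ modulo $q$. If we twist by $\overline\psi\circ\det$ and translate by $t(q)^{-1}$, a $\psi$-eigenvector becomes a $K_1(M)$-fixed vector in a twist of $\pi_{\rm fin}$. Such vectors span a space of dimension at most $\tau(M)$ by \cite{Ca}.

The vector in \eqref{eq:meanzero} is fixed by the subgroup $n^\pm(\Z_p)K'_p$ of $K_p$, which is given by $q\mid c$ or by $q\mid b$ according to the sign. Both subgroups are conjugate to the $p$-part of $K_0(Nq)$. Since $\pi$ has conductor $Nq^2$, the vector vanishes.
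\end{proof}

\subsection{Central values}
For any $\pi$ in the spectral decomposition of $L^2(G(\Q)\backslash G(\A))$ that is unramified outside $M$, the normalized Hecke eigenvalues $\lambda_\pi(n)$ with $(n,M)=1$ are real. Put $L^{(M)}(s,\pi)=\sum_{(n,M)=1}\lambda_\pi(n)n^{-s}$.

\begin{lemma}\label{lem:positive}
Suppose that the restriction of such a $\pi$ to $K$ contains a type $\rho$. Then $L^{(M)}(s,\pi)$ is entire and $L^{(M)}(1/2,\pi)\geq0$.
\end{lemma}

\begin{proof}
If $\pi$ is cuspidal, then $L(1/2,\pi)\geq0$ by Guo's theorem \cite{Gu}, and the omitted Euler factors are positive at $1/2$. By \eqref{eq:meanzero}, $\pi$ is not one-dimensional. Otherwise $\pi$ is an Eisenstein representation, and
\[
L^{(M)}(s,\pi)=L^{(M)}(s+it,\xi)L^{(M)}(s-it,\overline\xi)
\]
for some $t\in\R$ and some Dirichlet character $\xi$. It suffices to show that $\xi$ is non-trivial.

If $\xi$ is trivial and $p\mid q$, then $\pi_p$ is induced from an unramified character of the Borel subgroup. As $p^2\nmid N$, the orbits of $K_p$ on $\mathbb{P}^1(\Q_p)$ are represented by $0$ and $\infty$. Evaluation at one of these two points is then a non-zero functional on $\rho_p$ that is invariant under the upper or the lower triangular subgroup of $K_p$. So this subgroup fixes a non-zero vector of $\rho_p$. That vector is fixed by the diagonal matrices and is therefore a multiple of $v_p$, contrary to \eqref{eq:meanzero}.
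\end{proof}

\begin{lemma}\label{lem:hecke}
There is a smooth function $h$ of compact support in the identity component of $G(\R)$, depending only on $T$, with the following property. Every $\pi\in\cH(M)$ contains a unit vector $\phi=v_\infty\otimes v$ such that
\[
L(1/2,\pi)^2\ll M^\eps\int_{M^{-2}}^{M^2}|\pi(h)\phi(t(y))|^2\,\frac{dy}{y}+M^{-1}.
\]
\end{lemma}

\begin{proof}
Let $v_\infty$ be given in the Kirillov model by a fixed nonnegative bump function on $[1,2]$. Its Sobolev norms are bounded in terms of $T$. The Kirillov function of any smooth vector is $\ll\min(|y|^{1/3},|y|^{-100})$ times a fixed Sobolev norm \cite[Prop.\ 3.2.3]{MV}. So if $h$ is a sufficiently concentrated approximate identity, the Kirillov function $W_\pi$ of $\pi(h)v_\infty$ satisfies $|\int_{\R^\times} W_\pi\,d^\times y|\gg1$ uniformly in $\pi$.

The Fourier expansion reads
\[
\pi(h)\phi(t(y))=c_\pi\sum_{n\neq0}\frac{\lambda_\pi(|n|)}{\sqrt{|n|}}W_\pi(ny/q),
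\]
with $|c_\pi|\gg M^{-\eps}$ by Iwaniec's upper bound for the Petersson norm \cite{Iw}. Its integral against $dy/y$ over $(0,\infty)$ is $c_\pi L(1/2,\pi)\int W_\pi\,d^\times y$. The range $y>M^2$ contributes $O(|c_\pi|M^{-1})$. So does the range $y<M^{-2}$, after an application of the Fricke involution. Cauchy's inequality completes the proof.
\end{proof}

\subsection{The pre-trace formula}
Let $k=h*h^*$, where $h^*(g)=\overline{h(g^{-1})}$. Integration against $d_\rho\Phi_\rho$ over $K$, with its probability measure, is the orthogonal projection onto the $K'$-fixed vectors of the $\rho$-isotypic subspace. We compose this projection with convolution by $k$ and with the $n$-th Hecke operator, where $(n,M)=1$, and evaluate the kernel on the diagonal at $t(y)\in G(\R)$. The spectral expansion of the kernel \cite{GJ2} gives
\begin{equation}\label{eq:pretrace}
\int\lambda_\pi(n)\,d\fm_{\rho,y}(\pi)=\frac{c_Nd_\rho}{\sqrt n}\sum_{\substack{\gamma\in R\\ \det\gamma=n}}\Phi_\rho(\gamma)\,k\big(t(y)^{-1}\gamma t(y)\big).
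\end{equation}
Here $c_N\ll N^{1+\eps}$ is a constant multiple of $[K_0(1):K_0(N)]$. The measure $\fm_{\rho,y}$ is positive and independent of $n$. It is carried by the representations to which Lemma \ref{lem:positive} applies, the continuous spectrum included, and these have conductor dividing $M$. Its mass at a cuspidal $\pi$ is the sum of $|\pi(h)\phi(t(y))|^2$ over an orthonormal basis of the image in $\pi$ of the projection.

\section{Setting up the moment problem}\label{sec:setup}
By Lemma \ref{lem:positive}, the measure
\[
\omega_\rho=L^{(M)}(1/2,\pi)\int_{M^{-2}}^{M^2}\fm_{\rho,y}\,\frac{dy}{y}
\]
is positive. It plays the role of the cubic moment. Indeed, if $M$ is large and $\pi\in\cH(M)$ has type $\rho$ and $L(1/2,\pi)\geq1$, then Lemma \ref{lem:hecke} gives
\begin{equation}\label{eq:atom}
\omega_\rho(\{\pi\})\gg M^{-\eps}L(1/2,\pi)^3.
\end{equation}
For a Dirichlet character $\psi$ induced by the primitive character $\psi^*$, put
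\[
\cL(\psi)=\int_{\R}|L(1/2+it,\psi^*)|^4\frac{dt}{(1+|t|)^{10}},\qquad \cE(m)=\frac1m\sum_{\substack{\psi\bmod m\\ \psi\neq1}}\cL(\psi)^2.
\]

\begin{prop}\label{prop:moment}
For $\ell\leq M^{10}$ coprime to $M$ there are numbers $\Delta_\rho(\ell)\geq0$ such that
\begin{equation}\label{eq:twisted}
\int\lambda_\pi(n)\,d\omega_\rho\ll M^\eps Nq\big(n^{-1/2}+\Delta_\rho(\ell)\big)\qquad\text{for all }n\mid\ell,
\end{equation}
and
\begin{equation}\label{eq:meansquare}
\sum_\rho\Delta_\rho(\ell)^2\ll M^\eps\frac{\ell}{N}\,\cE(q\ell).
\end{equation}
If $\rho$ is the type of a form $f\otimes\chi$ as in Theorem \ref{thm:level}, then also
\begin{equation}\label{eq:pointwise}
\Delta_\rho(\ell)^2\ll M^\eps\frac{\ell}{N}.
\end{equation}
\end{prop}

The proof begins here and is completed in Section \ref{sec:S}. By the Hecke relations,
\[
\sum_{(n,M)=1}\frac{\lambda_\pi(\ell n)}{n^s}=L^{(M)}(s,\pi)\sum_{e\mid\ell}\frac{\mu(e)\lambda_\pi(\ell/e)}{e^s}.
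\]
Let $\lambda_\pi^\flat(\ell)$ be the value of the last sum at $s=1/2$, so that
\begin{equation}\label{eq:invert}
\lambda_\pi(n)=\sum_{e\mid n}e^{-1/2}\lambda^\flat_\pi(n/e).
\end{equation}
Fix a smooth function $U$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Since $L^{(M)}(s,\pi)$ is entire, a contour shift and the functional equation give
\[
\sum_{(n,M)=1}\frac{\lambda_\pi(\ell n)}{\sqrt n}U\Big(\frac n{X_0}\Big)=\lambda^\flat_\pi(\ell)L^{(M)}(1/2,\pi)+O\big((M(1+|t_\pi|))^{O(1)}X_0^{-1}\big),
\]
where $1/4+t_\pi^2$ is the Casimir eigenvalue. Applying \eqref{eq:pretrace} with $n=1$ and with a power of the Casimir operator acting on $h$, we see that any fixed power of $1+|t_\pi|$ has integral $\ll M^{O(1)}$ against $\fm_{\rho,y}$. So we may choose a power of two $X_0\leq M^{O(1)}$ for which the total contribution of the error term is $O(M^{-10})$.

Put $U_0(x)=U(x)-U(2x)$, and decompose $U(n/X_0)=\sum_XU_0(n/X)$ with $X=1,2,4,\dots,X_0$. Then \eqref{eq:pretrace} yields
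\begin{equation}\label{eq:geometric}
\int\lambda_\pi^\flat(\ell)\,d\omega_\rho=c_Nd_\rho\sum_X\int_{M^{-2}}^{M^2}S_\rho(\ell)\,\frac{dy}{y}+O(M^{-10}),
\end{equation}
where
\begin{equation}\label{eq:Sdef}
S_\rho(\ell)=\frac{\sqrt\ell}{AD}\sum_{\substack{a,b,c,d\in\Z,\ (ad,N)=1\\ \ell\mid ad-Nbc}}\Phi_\rho(a,b,c,d)\,W\Big(\frac aA,\frac bB,\frac cC,\frac dD\Big)
\end{equation}
and
\[
A=D=\sqrt{\ell X},\qquad B=yA,\qquad C=\frac{A}{Ny}.
\]
The weight is $W(g)=k(g)U_0(\det g)/\det g$ on the real $2\times2$ matrices of positive determinant, and zero elsewhere. It is a fixed function in $C_c^\infty(\R^4)$. Note that $AD=NBC$.

\section{The calculation of $\Phi_\rho$}\label{sec:Phi}
Quadruples of units $\xi=(\xi_1,\xi_2,\xi_3,\xi_4)$ act on $(\Z/m\Z)^4$ coordinatewise. For a function $\Psi$ on $(\Z/m\Z)^4$ and a character $\psi$ modulo $m$, let $\Psi^\psi$ be the component of $\Psi$ that transforms by $\psi(\xi_1\xi_4/\xi_2\xi_3)$. Call $\Psi$ \emph{balanced} if it is invariant under all $\xi$ with $\xi_1\xi_4=\xi_2\xi_3$. In that case
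\begin{equation}\label{eq:components}
\Psi=\sum_{\psi\bmod m}\Psi^\psi,\qquad \Psi^\psi(a,b,c,d)=\frac1{\varphi(m)}\sum_{\xi\bmod m}\overline\psi(\xi)\Psi(\xi a,b,c,d).
\end{equation}
The function $\Phi_\rho$ is balanced, being invariant under $\Gamma'$ on both sides. We write $\|\cdot\|$ for the $\ell^2$-norm with respect to counting measure. Since $\Phi_\rho$ and its components factor over the primes dividing $q$, it is enough to study them for $q=p^j$.

\subsection{The case of $\psi$ trivial}
Let $u$ be the indicator function of the units modulo $p^j$, and let $r^\pm(x)=\Phi_\rho(n^\pm(x))$. The functions $r^\pm$ are bounded by $1$ and depend only on $(x,p^j)$. By \eqref{eq:meanzero} they have mean zero.

\begin{lemma}\label{lem:trivial}
For $q=p^j$ we have
\[
\Phi_\rho^1(a,b,c,d)=u(a)u(d)r^+(b)r^-(c)+\epsilon\,u(b)u(c)r^+(a)r^-(d),
\]
where $\epsilon=0$ if $p\mid N$, and $\epsilon=\pm1$ otherwise.
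\end{lemma}

\begin{proof}
Suppose first that $p\nmid ad$ and $p\mid Nbc$. With $\delta=ad-Nbc$ we have
\[
\gamma=n^-(c/a)\,n^+(ab/\delta)\,\diag(a,\delta/a).
\]
If $b$ is replaced by $\xi b$ and $\xi$ runs over the units, then $ab/\delta$ runs uniformly over the unit multiples of $b$. The resulting average of $\rho(n^+(ab/\delta))v$ is the projection of $\rho(n^+(b))v$ onto the $\Gamma'$-fixed line. Hence $\Phi^1_\rho=r^+(b)r^-(c)$, as claimed. If $p\mid ad$ and $p\mid Nbc$, both sides vanish. This settles the case $p\mid N$.

Now let $p\nmid N$. The element $w=(0,1,1,0)$ normalizes $\Gamma'$ and has central square, so $\rho(w)v=\epsilon v$ with $\epsilon=\pm1$. Since $\gamma w=(Nb,a,d,Nc)$, we get
\begin{equation}\label{eq:symmetry}
\Phi_\rho(a,b,c,d)=\epsilon\,\Phi_\rho(Nb,a,d,Nc).
\end{equation}
This gives the formula when $p\mid ad$ and $p\nmid bc$.

Finally, fix units $a$ and $c$. Both sides of the formula sum to zero over all $b,d$. For the left side this follows from \eqref{eq:meanzero}, because right multiplication by $n^+(x)$ preserves $a$ and $c$. The two sides agree when $p\mid bd$, and each is constant when $p\nmid bd$. So they agree everywhere.
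\end{proof}

\subsection{The case of a twist by $\chi$}
The next lemma is needed only for Theorems \ref{thm:level} and \ref{thm:mostN}. We use the theorem of Petrow and Young \cite[Thm.\ 6.9]{PY2} that, for $q=p$ or $p^2$, $\chi$ primitive and any $\psi$ modulo $q$,
\begin{equation}\label{eq:g}
g(\chi,\psi):=\sum_{s,z\bmod q}\chi(s)\overline\chi(s+1)\overline\chi(z)\chi(z+1)\psi(sz-1)\ll q.
\end{equation}

\begin{lemma}\label{lem:twist}
Let $\rho$ be the type of a form $f\otimes\chi$ as in Theorem \ref{thm:level}. Then $\|\Phi_\rho^\psi\|\ll q^{1+\eps}$ for every $\psi$ modulo $q$.
\end{lemma}

\begin{proof}
It suffices to prove the bound $O(q)$ for $q=p$ or $p^2$, and we may assume that $p$ is odd. After rescaling $c$ by a unit we may take $N=1$.

The conductor of $f$ at $p$ divides $q$. Hence its local component is a principal series with one unramified character, or, for quadratic $\chi$, possibly an unramified twist of the Steinberg representation. It follows, after interchanging $\chi$ and $\overline\chi$ if necessary, that the complex conjugate of $\rho$ lies in the space of functions $\chi(\det g)F(c,d)$ on $\GL_2(\Z/q\Z)$. Here $(c,d)$ is the bottom row of $g$, and $F(\xi c,\xi d)=\overline\chi^2(\xi)F(c,d)$. As $\chi$ is primitive, the $\Gamma'$-fixed line is spanned by $F(c,d)=\overline\chi(cd)$. Therefore
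\begin{equation}\label{eq:explicit}
\Phi_\rho(a,b,c,d)=\frac{\chi(ad-bc)}{\varphi(q)}\sum_{x\bmod q}\chi(x)\overline\chi(ax+c)\overline\chi(bx+d).
\end{equation}
In particular $\varphi(q)r^\pm$ is the Ramanujan sum modulo $q$. So $\|r^\pm\|\ll1$, and Lemma \ref{lem:trivial} gives $\|\Phi^1_\rho\|\ll q$.

Let $\psi\neq1$. Then $|\Phi_\rho^\psi|$ is invariant under scaling the coordinates by units, and it vanishes if some coordinate is zero. By \eqref{eq:components} and \eqref{eq:explicit},
\[
\varphi(q)^2\,\Phi_\rho^\psi(1,1,1,1)=\sum_{x,y\bmod q}\chi(y-x)\overline\chi(x+1)\overline\chi(y+1)\psi(x)\overline\psi(y).
\]
The substitution $x=(sz-1)/(z+1)$, $y=-1/(z+1)$ turns this sum into $\chi\psi(-1)g(\chi,\psi)$. By \eqref{eq:g}, the points whose coordinates are all units contribute $O(q^2)$ to $\|\Phi_\rho^\psi\|^2$. This finishes the case $q=p$.

For $q=p^2$, by \eqref{eq:symmetry} it remains to consider $p\nmid ad$ and $p\mid bc$. Write the summand of \eqref{eq:explicit} as $\overline\chi(a+c\overline x)\overline\chi(d+bx)$. If $p$ divides just one of $b$ and $c$, then one factor is constant on each class modulo $p$ and the other sums to zero on it, so $\Phi_\rho=0$. Lastly, if $\chi(1+px)=e^{2\pi i\alpha x/p}$, then $(p-1)\Phi_\rho(1,pb,pc,1)$ is the Kloosterman sum $S(\alpha b,\alpha c;p)$. Hence $(p-1)^2\Phi^\psi_\rho(1,p,p,1)$ is either zero or a product of two Gauss sums modulo $p$. The orbit of $(1,p,p,1)$ has at most $p^6$ points, so it contributes $O(p^4)$.
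\end{proof}

\section{Estimation of $S_\rho$}\label{sec:S}
Let $m=q\ell$. Let $E$ be the indicator function of $\ell\mid ad-Nbc$ on $(\Z/\ell\Z)^4$. It is balanced, and by \eqref{eq:components},
\begin{equation}\label{eq:E1}
|E^\psi|\leq E^1=\sum_{g\mid\ell}\frac{\mathbf 1_{(ad,\ell)=(bc,\ell)=g}}{\varphi(\ell/g)}.
\end{equation}
There are at most $\ell^2\tau(g)/g$ pairs $a,d$ modulo $\ell$ with $g\mid ad$, so
\begin{equation}\label{eq:Enorm}
\|E^\psi\|\ll\ell^{1+\eps}.
\end{equation}
For $x\in(\Z/m\Z)^4$, let $\beta(x)$ be the sum of $W(a/A,b/B,c/C,d/D)$ over the integer points congruent to $x$ with $(ad,N)=1$. Write each character modulo $m$ as $\psi=\psi_1\psi_2$, with $\psi_1$ modulo $q$ and $\psi_2$ modulo $\ell$. Then
\begin{equation}\label{eq:Sexpand}
S_\rho(\ell)=\frac{\sqrt\ell}{AD}\sum_{\psi\bmod m}\ \sum_{x\bmod m}\Phi_\rho^{\psi_1}(x)E^{\psi_2}(x)\beta^{\overline\psi}(x).
\end{equation}
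Let $S^0_\rho(\ell)$ be the term $\psi=1$, and let $S'_\rho(\ell)$ be the sum of the other terms.

By Fourier inversion, $W$ is an integral, against a rapidly decaying weight, of products $w_1(x_1)\cdots w_4(x_4)$ of smooth functions with fixed compact support. The estimates below involve finitely many derivatives of the $w_i$, so in proving them we may assume that $W$ is such a product.

\subsection{The trivial character}
\begin{lemma}\label{lem:S0}
We have $S_\rho^0(\ell)\ll M^\eps\ell^{-1/2}$.
\end{lemma}

\begin{proof}
The sum $S^0_\rho(\ell)$ is \eqref{eq:Sdef} with $\Phi_\rho E$ replaced by $\Phi^1_\rho E^1$. Insert Lemma \ref{lem:trivial} at each prime dividing $q$, insert \eqref{eq:E1}, and fix the greatest common divisors $e_1,\dots,e_4$ of $a,b,c,d$ with $\ell$. We obtain $O(M^\eps)$ terms. Each is $\pm\sqrt\ell/(AD\varphi(\ell/g))$ times a product of four sums of the form $\sum_a\theta_1(a)w_1(a/A)$, where $g\mid e_1e_4$ and $g\mid e_2e_3$. The coefficients $\theta_i$ are bounded by $1$, are supported on multiples of $e_i$, and depend only on the greatest common divisor with $Nm$.

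Consider the factors at one fixed prime $p\mid q$. Either $\theta_1(0)=\theta_4(0)=0$ and $\theta_2,\theta_3$ have mean zero, or $p\nmid N$ and the same holds with the two pairs interchanged. In the first case the sums over $a$ and $d$ together are $\ll AD/(e_1e_4)\leq AD/g$. Write $\theta_2(b)=\sum_{e\mid(b,Nm)}\kappa_e$, so that $|\kappa_e|\leq\tau(e)$ and $\sum_e\kappa_e/e=0$. Since
\[
\sum_{b\equiv0\,(e)}w_2(b/B)=\frac Be\int w_2+O(1),
\]
the sum over $b$ is $O(M^\eps)$, and so is the sum over $c$. The term is therefore $\ll M^\eps\ell^{-1/2}$. The second case is the same, because $BC\leq AD$.
\end{proof}

\subsection{The non-trivial characters}
\begin{lemma}\label{lem:beta}
For $\psi\neq1$ and arbitrary $A,B,C,D>0$ we have
\[
\|\beta^\psi\|\ll M^\eps m^{-2}(ABCD)^{1/2}\cL(\psi).
\]
The same bound holds if the condition $(ad,N)=1$ is omitted.
\end{lemma}

\begin{proof}
The function $\beta$ is a product of four functions $\beta_i$ on $\Z/m\Z$, and $\beta^\psi$ is the product of their components that transform by $\psi$ or $\overline\psi$. For $e\mid m$, the restriction of the $\psi$-component of $\beta_1$ to the set $(x,m)=e$ vanishes unless the conductor of $\psi$ divides $m/e$. In that case its squared norm is
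\[
\frac1{\varphi(m/e)}\Big|\sum_{(a,m/e)=(ea,N)=1}\overline{\psi^*}(a)\,w_1(ea/A)\Big|^2 .
\]
The term $a=0$ is absent. For each sign of $a$ we apply Mellin inversion and move to the line $\mathrm{Re}(s)=1/2$, crossing no pole. The expression is then $\ll M^\eps m^{-1}AI^2$, where
\[
I=\int_\R|L(1/2+it,\psi^*)|(1+|t|)^{-10}\,dt.
\]
Sum over $e$ and treat the other three factors in the same way. Finally, $I^4\ll\cL(\psi)$ by H\"older's inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:moment}]
Define
\begin{equation}\label{eq:Delta}
\Delta_\rho(\ell)=\frac{d_\rho}{q}\sum_{n\mid\ell}\sum_X\int_{M^{-2}}^{M^2}|S'_\rho(n)|\,\frac{dy}y .
\end{equation}
Then \eqref{eq:twisted} follows from \eqref{eq:invert}, \eqref{eq:geometric} and Lemmas \ref{lem:type} and \ref{lem:S0}. The sums and the integral in \eqref{eq:Delta} have total mass $O(M^\eps)$, and $n\cE(qn)\leq\ell\cE(q\ell)$ for $n\mid\ell$. For \eqref{eq:meansquare} it therefore suffices to show that
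\begin{equation}\label{eq:bessel}
\sum_\rho d_\rho|S'_\rho(\ell)|^2\ll\frac{M^\eps}{N}\sum_{\substack{\psi\bmod m\\ \psi\neq1}}\cL(\psi)^2.
\end{equation}

For $x_1\in(\Z/q\Z)^4$ put
\[
\nu_{\psi_1}(x_1)=\sum_{\substack{\psi_2\bmod\ell\\ \psi_1\psi_2\neq1}}\ \sum_{x_2\bmod\ell}E^{\psi_2}(x_2)\,\beta^{\overline{\psi_1\psi_2}}(x_1,x_2),\qquad\nu=\sum_{\psi_1}\nu_{\psi_1}.
\]
The function $\nu_{\psi_1}$ transforms by $\overline{\psi_1}$. So these functions are mutually orthogonal, and \eqref{eq:Sexpand} becomes
\[
S'_\rho(\ell)=\frac{\sqrt\ell}{AD}\sum_{x_1\bmod q}\Phi_\rho(x_1)\nu(x_1).
\]
Here $\nu$ does not depend on $\rho$. By Schur orthogonality the $\Phi_\rho$ are mutually orthogonal, with $\|\Phi_\rho\|^2=|\Gamma|/d_\rho\leq q^4/d_\rho$. By Bessel's inequality, the left side of \eqref{eq:bessel} is at most $\ell(AD)^{-2}q^4\|\nu\|^2$. By \eqref{eq:Enorm}, Lemma \ref{lem:beta} and Cauchy's inequality in $\psi_2$,
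\[
\|\nu_{\psi_1}\|^2\ll M^\eps\,\frac{\ell^3}{m^4}\,\frac{(AD)^2}{N}\sum_{\psi_2:\ \psi_1\psi_2\neq1}\cL(\psi_1\psi_2)^2 .
\]
Summing over $\psi_1$ gives \eqref{eq:bessel}.

If Lemma \ref{lem:twist} applies to $\rho$, we instead use Cauchy's inequality on each term of \eqref{eq:Sexpand}. This gives
\[
S'_\rho(\ell)\ll M^\eps\Big(\frac\ell N\Big)^{1/2}\frac1m\sum_{\psi\neq1}\cL(\psi).
\]
The classical fourth moment estimate $\sum_{\psi\bmod m}\cL(\psi)\ll m^{1+\eps}$ \cite[Ch.\ 10]{Mon} now yields \eqref{eq:pointwise}.
\end{proof}

\subsection{Averaging over $N$}
\begin{lemma}\label{lem:overN}
Assume GRH, and fix $\chi$ as in Theorem \ref{thm:level}. Then
\[
\sum_{\substack{Z<N\leq2Z\\ (N,q\ell)=1}}\ \sum_\rho\Delta_\rho(\ell)^2\ll(qZ)^\eps\Big(\frac\ell Z+\frac1q\Big)
\]
for $\ell\leq (Zq^2)^{10}$ coprime to $q$, where $\rho$ runs over the types of the forms $f\otimes\chi$ of level $Nq^2$.
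\end{lemma}

\begin{proof}
Enlarging the ranges in \eqref{eq:Delta} so that they do not depend on $N$, it suffices to prove the same bound for $\sum|S'_\rho(\ell)|^2$ with $X$ and $y$ fixed. By \eqref{eq:explicit} we have $(\Phi_\rho E)(a,b,c,d)=\Psi(a,b,Nc,d)$ for a function $\Psi$ modulo $m$ that is independent of $N$. There are $O(1)$ choices for $\Psi$, coming from the prime $2$, and $\|\Psi^\psi\|\ll m^{1+\eps}$. Detecting $(ad,N)=1$ by M\"obius inversion, we get
\[
S'_\rho(\ell)=\sum_{e,e'\mid N}\mu(e)\mu(e')\sum_{\psi\neq1}\overline\psi(N)\psi(ee')\,\frac{\sqrt\ell}{A^2}\sum_{a,b,c,d}\Psi^\psi(a,b,c,d)\,W\Big(\frac{ea}A,\frac b{yA},\frac{Nyc}A,\frac{e'd}A\Big).
\]
Separate the variable $N/Z\in[1,2]$ from $W$ by Fourier inversion. The coefficient $c_\psi$ of $\overline\psi(N)$ is then independent of $N$. By Lemma \ref{lem:beta} and the Lindel\"of bound $\cL(\psi)\ll m^\eps$, which follows from GRH,
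\[
|c_\psi|^2\ll(qZ)^\eps\frac{\ell}{ee'Zm^2}.
\]
Orthogonality of characters gives $\sum_{N\leq2Z}|\sum_\psi c_\psi\overline\psi(N)|^2\leq(2Z+m)\sum_\psi|c_\psi|^2$. The lemma follows on applying Cauchy's inequality to the divisors $e,e'$ and summing over $e,e'\leq2Z$.
\end{proof}

\section{Amplification}\label{sec:amp}
Fix a small $\eta>0$, and suppose that $M$ is large in terms of $\eta$. For $Y\geq M^\eta$, let $\cP$ be the set of primes in $(Y,2Y]$ that do not divide $M$, and put $P=|\cP|\sim Y/\log Y$.

\begin{lemma}\label{lem:amp}
Let $j\in\{1,2\}$, $V\geq1$, and
\begin{equation}\label{eq:Yrange}
M^\eta\max(1,NqV^{-3})\leq Y\leq M^2.
\end{equation}
Let $\cF$ be the set of $\pi\in\cH(M)$ of type $\rho$ with $L(1/2,\pi)\geq V$ and $\sum_{p\in\cP}\lambda_\pi(p^j)^2\geq P/4$. Then
\[
|\cF|\leq\sum_{p,p'\in\cP}\Delta_\rho\big((pp')^j\big)^2.
\]
\end{lemma}

\begin{proof}
For $\pi\in\cF$, let $x_\pi\in\R^{\cP}$ be the unit vector in the direction of $(\lambda_\pi(p^j))_p$. Put
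\[
H_{pp'}=\sum_{\pi\in\cF}x_\pi(p)x_\pi(p'),\qquad \sigma=\sum_{p,p'}H_{pp'}^2=\sum_{\pi,\pi'\in\cF}\langle x_\pi,x_{\pi'}\rangle^2\geq|\cF|.
\]
The amplifier $\mathcal A(\pi')=\sum_{p,p'}H_{pp'}\lambda_{\pi'}(p^j)\lambda_{\pi'}(p'^j)$ is a sum of squares, hence nonnegative on the whole spectrum. Its values on $\cF$ add up to at least $P\sigma/4$. So \eqref{eq:atom} gives
\[
\int\mathcal A\,d\omega_\rho\gg M^{-\eps}V^3P\sigma.
\]
On the other hand, we may expand $\mathcal A$ by the Hecke relations and apply \eqref{eq:twisted}. The terms $n^{-1/2}$ contribute
\[
\ll\sum_pH_{pp}+Y^{-1}\sum_{p,p'}|H_{pp'}|\leq|\cF|(1+P/Y)\ll\sigma .
\]
Let $\Sigma$ denote the sum in the statement. By Cauchy's inequality, the terms $\Delta_\rho$ contribute $\ll(\sigma\Sigma)^{1/2}$. Thus
\[
V^3P\sigma\ll M^\eps Nq\big(\sigma+(\sigma\Sigma)^{1/2}\big).
\]
By \eqref{eq:Yrange} we have $V^3P\gg M^{\eta/2}Nq$. For large $M$ it follows that $2\sigma\leq\sigma+(\sigma\Sigma)^{1/2}$, and so $|\cF|\leq\sigma\leq\Sigma$.
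\end{proof}

Call $\pi\in\cH(M)$ \emph{$Y$-regular} if $\sum_{p\in\cP}\lambda_\pi(p)^2\geq P/2$. Since $\lambda_\pi(p)^2=1+\lambda_\pi(p^2)$, a form that is not $Y$-regular satisfies
\begin{equation}\label{eq:irregular}
\sum_{p\in\cP}\lambda_\pi(p^2)<-\frac P2,\qquad\text{and hence}\qquad\sum_{p\in\cP}\lambda_\pi(p^2)^2\geq\frac P4.
\end{equation}
So for every form the eigenvalue condition of Lemma \ref{lem:amp} holds with $j=1$ or with $j=2$.

To see that $j=1$ is almost always available, we use the large sieve of Thorner and Zaman \cite{TZ}. It implies that, for an absolute constant $c_0$,
\begin{equation}\label{eq:TZ}
\sum_\Pi\Big|\sum_{\substack{n\leq X\\ (n,q_\Pi)=1}}\alpha_n\lambda_\Pi(n)\Big|^2\ll(XQ)^\eps(X+Q^{c_0})\sum_{n\leq X}|\alpha_n|^2 .
\end{equation}
Here $\Pi$ runs over the cuspidal representations of $\GL_2$ and $\GL_3$ over $\Q$ with central character of finite order and analytic conductor at most $Q$, and $q_\Pi$ is the conductor. For dihedral forms we also need the following condition on a quadratic character $\xi$:
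\begin{equation}\label{eq:quadratic}
\Big|\sum_{Y'<p\leq2Y'}\xi(p)\Big|\leq\frac{Y'}{10\log Y'}.
\end{equation}

\begin{lemma}\label{lem:regular}
There is an integer $r=r(\eta)$ with the following property. Let $M_0$ be large, $\cF\subset\bigcup_{M\leq M_0}\cH(M)$, and $M_0^\eta\leq Y\leq M_0^2$. Suppose that every character occurring in the adjoint lift of a member of $\cF$ satisfies \eqref{eq:quadratic} for $Y'=Y,2Y,\dots,2^{r-1}Y$. Then the members of $\cF$ that are not $Y'$-regular for any of these $Y'$ lie in $O(M_0^\eps)$ classes under quadratic twisting.
\end{lemma}

\begin{proof}
At unramified primes $\lambda_\pi(p^2)=\lambda_{\Ad\pi}(p)$. By \cite{GJ1} there are three possibilities for $\Ad\,\pi$. It is a cuspidal $\Pi$ on $\GL_3$, or the sum of a cuspidal $\Pi$ on $\GL_2$ and its central character, or the sum of three characters. The characters that occur are quadratic, non-trivial, and unramified wherever $\pi$ is.

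Let $\pi$ be one of the forms in question. By \eqref{eq:irregular} and \eqref{eq:quadratic} the third case is impossible. In the other two, $\Pi$ has analytic conductor $M_0^{O(1)}$, and for each $Y'$,
\[
\Big|\sum_{Y'<p\leq2Y',\ p\nmid q_\Pi}\lambda_\Pi(p)\Big|\gg\frac{Y}{\log Y},
\]
since the $O(1)$ primes in this range that divide the level contribute $O(Y^{1/2})$. The product of these $r$ sums is a sum of $\lambda_\Pi(n)$ over a set of square-free $n\ll Y^r$. If $r$ is large in terms of $\eta$, then \eqref{eq:TZ} leaves only $O(M_0^\eps)$ possibilities for $\Pi$. Finally, $\Pi$ determines $\Ad\,\pi$, which determines $\pi$ up to twist by Ramakrishnan's theorem \cite[Thm.\ 4.1.2]{Ra}. The twisting character has trivial square because the central characters are trivial.
\end{proof}

\section{Completing the proofs of the theorems}\label{sec:final}
\subsection{The twelfth moment}
Call $M=Nq^2$ \emph{admissible} if
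\begin{enumerate}
\item[(i)] $\sum_{\ell\leq L}\cE(q\ell)\leq M^\eta L$ for $1\leq L\leq M^{10}$, and
\item[(ii)] every non-trivial primitive quadratic character unramified outside $M$ satisfies \eqref{eq:quadratic} for all powers of two $Y'\in[M^\eta,M^2]$.
\end{enumerate}

\begin{prop}\label{prop:twelfth}
Let $M$ be admissible. Then $L(1/2,\pi)^3\ll M^\eta Nq$ for all $\pi\in\cH(M)$. After the removal of $O(M^\eta)$ forms,
\[
\sum_{\pi\in\cH(M)}L(1/2,\pi)^{12}\ll M^{10\eta}N^3q^4.
\]
In particular, if $N=1$, then the sum over all forms is $\ll M^{10\eta}q^4$.
\end{prop}

\begin{proof}
We may assume that $M$ is large. The first claim follows from \eqref{eq:atom}, condition (i), and Proposition \ref{prop:moment} with $\ell=1$.

Since $|\cH(M)|\ll M^{1+\eps}$, the forms with $L(1/2,\pi)<1$ may be ignored. We divide the others into $O(\log M)$ ranges $V\leq L(1/2,\pi)<2V$, with $1\leq V^3\ll M^\eta Nq$. Let $Y$ be the least power of two satisfying \eqref{eq:Yrange}, so that $Y\ll M^{2\eta}NqV^{-3}$.

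A quadratic character that twists one member of $\cH(M)$ into another is unramified outside $M$, so there are $O(M^\eps)$ such characters. By Lemma \ref{lem:regular} and (ii), all but $O(M^\eps)$ forms are $2^iY$-regular for some $0\leq i<r$. For each $i$ we apply Lemma \ref{lem:amp} with $j=1$ and sum over $\rho$. By \eqref{eq:meansquare} and (i), the number of these forms with $L(1/2,\pi)\geq V$ is
\[
\ll M^\eps\frac{Y^2}{N}\sum_{\ell\leq4^rY^2}\cE(q\ell)\ll M^{\eta+\eps}\frac{Y^4}N\ll M^{9\eta+\eps}\frac{N^3q^4}{V^{12}}.
\]
This proves the second claim. When $N=1$, the removed forms contribute $O(M^{5\eta}q^4)$ by the first claim.
\end{proof}

Under GRH we have $\cE(m)\ll m^\eps$, and the sum in \eqref{eq:quadratic} is $\ll Y'^{1/2}\log^2(MY')$. Thus every large $M$ is admissible. As $\eta$ is arbitrary, this proves Theorem \ref{thm:twelfth} and the second part of Theorem \ref{thm:general}.

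\begin{proof}[Proof of Theorem \ref{thm:almostall}]
It suffices to show that $M=q^2$ is admissible for all but $O(Q(\log Q)^{-A})$ of the integers $q\in[Q^{1/2},Q]$. Huxley's large sieve estimate (see \cite[Thm.\ 7.34]{IK}) gives
\[
\sum_{m\leq x}\ \sideset{}{^*}\sum_{\psi\bmod m}|L(1/2+it,\psi)|^8\ll\big(x(1+|t|)\big)^{2+\eps},
\]
where the inner sum is over primitive characters. Hence $\sum_{m\leq x}\cE(m)\ll x^{1+\eps}$, and
\[
\sum_{q\leq Q}\sum_{\ell\leq L}\cE(q\ell)\ll(QL)^{1+\eps}.
\]
Letting $L$ run over powers of two, we see that (i) fails for only $O(Q^{1-\eta/2})$ values of $q$.

If (ii) fails, there is a quadratic character $\xi$, of conductor $q_\xi\mid8q$, that violates \eqref{eq:quadratic} for some power of two $Y'\in[Q^\eta,Q^4]$. Raise the sum in \eqref{eq:quadratic} to the power $\lceil2/\eta\rceil$ and apply the classical large sieve. This shows that there are $\ll(\log Q)^{O(1/\eta)}$ such characters in all. By the Siegel--Walfisz theorem, each $q_\xi$ exceeds any fixed power of $\log Q$ when $Q$ is large. Each $\xi$ affects at most $8Q/q_\xi$ values of $q$, and the theorem follows.
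\end{proof}

\subsection{The additional level}
\begin{proof}[Proof of Theorem \ref{thm:level} and the first part of Theorem \ref{thm:general}]
Let $\pi$ be the form in question, $\rho$ its type, and $V=L(1/2,\pi)$. We may assume that $V\geq1$ and that $M$ is large. In both situations \eqref{eq:pointwise} holds, since under GRH it is a consequence of \eqref{eq:meansquare}. Taking $\ell=1$ gives $V^3\ll M^\eps Nq$, so
\[
Y:=M^\eta\max(1,NqV^{-3})\ll M^{2\eta}NqV^{-3}.
\]
By \eqref{eq:irregular}, the set $\cF$ of Lemma \ref{lem:amp} contains $\pi$ for $j=1$ or for $j=2$. Hence $1\ll M^\eps Y^6/N$. It follows that $V^3\ll M^{3\eta}N^{5/6}q$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mostN}]
Put $M_0=2Zq^2$, which we may assume to be large, and $V=q^{1/3}Z^{1/6+\delta}$. The choice $Y=2M_0^\eta Z^{1/2-3\delta}$ satisfies \eqref{eq:Yrange} for every $N\in(Z,2Z]$.

Since $N>1$ is square-free, each form $f\otimes\chi$ has a Steinberg component, so its adjoint lift is cuspidal. At the primes not dividing $q$ these forms have conductor exponent at most one. So a quadratic character that twists one of them into another is unramified outside $q$. By Lemma \ref{lem:regular}, all but $O(M_0^\eps)$ of the forms are $2^iY$-regular for some $0\leq i<r$. By Lemma \ref{lem:amp} with $j=1$ and Lemma \ref{lem:overN}, the number of these with central value at least $V$ is
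\[
\ll M_0^\eps\,Y^2\Big(\frac{Y^2}Z+\frac1q\Big)\ll M_0^{5\eta}Z^{1-6\delta}.\qedhere
\]
\end{proof}

\end{document}
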